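\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\M}{{\cal M}}
\newcommand{\I}{{\rm I}}
\newcommand{\ii}{{\rm i}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\nn}{{\mathbf n}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tex}{t_{\rm ex}}

\begin{document}

\title{\bf Averaging and stability of the semi--major axes through orbit crossings in the planetary problem\thanks{{\bf MSC numbers:} 70F10, 70F15, 34C29, 37J40. {\bf Keywords:} averaging principle; Laplace--Lagrange theorem; close encounters.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnotesize
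We study the spatial planetary problem, with any number of planets of masses of order $\mu$, in the whole region where the osculating orbits are ellipses. Eccentricities and inclinations are arbitrary, and the ellipses may cross. We prove that, outside a set of initial data whose measure tends to zero with $\mu$, the ellipses follow the secular equations through all their crossings, with an error $\mu^{1/3-\epsilon}$, on any time interval of length $T/\mu$. We also prove that the semi--major axes remain nearly constant for the longer time $\mu^{-4/3+\epsilon}$. Thus the averaging principle and the Laplace--Lagrange theorem hold in measure with no assumption on the distance between the orbits.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Description of the results}

Let a Sun of mass $1$ and $n\ge2$ planets of masses $\mu m_i$ move in $\R^3$, with $m_i\in[0,1]$ fixed and $0<\mu\le\frac12$. If $x_i$ is the heliocentric position of the $i^{\rm th}$ planet, $\kappa_i:=\sqrt{1+\mu m_i}$ and $v_i:=\dot x_i/\kappa_i$, Newton's equations are those of the vector--field $X=N+\mu P$, where
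\begin{gather}
N=\sum_i\kappa_i\Big(v_i\cdot\partial_{x_i}-\frac{x_i}{|x_i|^3}\cdot\partial_{v_i}\Big),\qquad P=\sum_i\kappa_i^{-1}F_i\cdot\partial_{v_i},\nonumber\\
F_i=-\sum_{j\ne i}m_j\Big(\frac{x_i-x_j}{|x_i-x_j|^3}+\frac{x_j}{|x_j|^3}\Big).\label{F}
\end{gather}
The two terms in \eqref{F} are the {\it direct} and the {\it indirect} force. The field $N$ preserves the {\it elements} $\I_i=(h_i,G_i,e_i)\in\R^7$,
\[
h_i=\frac{|v_i|^2}2-\frac1{|x_i|}=-\frac1{2a_i},\qquad G_i=x_i\times v_i,\qquad e_i=v_i\times G_i-\frac{x_i}{|x_i|}.
\]
In the region $\Omega:=\{h_i<0,\ G_i\ne0\ \ \forall i\}$ they define $n$ ellipses, with semi--major axes $a_i$ and eccentricities $|e_i|$. The vector $\I=(\I_1,\dots,\I_n)$ ranges in a $5n$--dimensional manifold $\M\subset\R^{7n}$. We write $\av{\cdot}$ for the average over the mean anomalies $\ell_1,\dots,\ell_n$.

Secular theory replaces Newton's equations with the equations of Gauss
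\begin{equation}\label{sec}
\frac{d\I}{d\tau}=S(\I),\qquad S_i:=\av{F_i\cdot\partial_{v_i}\I_i},\qquad \tau=\mu t .
\end{equation}
The indirect force has zero average. Moreover, $F_i$ is a gradient with respect to $x_i$, so the $h_i$--components of $S$ vanish and the $a_i$ are constant under \eqref{sec}. This is the theorem of Laplace and Lagrange (see \cite{Las} for its history).

Both the definition of $S$ and the classical arguments which relate it to $X$ break down on the {\it crossing set} $\Sigma\subset\M$, where two of the ellipses meet. This set has codimension one, and an open set of solutions of \eqref{sec} reaches it (Proposition~\ref{occur}). Above $\Sigma$ the perturbation is unbounded, and one encounter at a distance of order $\mu$ can change the elements by a quantity of order one. Hence \eqref{sec} cannot describe all the motions. We shall prove that it describes most of them.

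Following Gronchi and Milani \cite{GM}, we call {\it generalised solution} a continuous curve in $\M$ which meets $\Sigma$ at a locally finite set of times and solves \eqref{sec} at all other times. We fix any $0<a_-<a_+$ and let
\[
\K:=\{(x,v)\in\Omega:\ a_-\le a_i\le a_+\ \ \forall i\}.
\]
This set has finite volume. We denote by $\PP$ the normalised Lebesgue measure on it.

\medskip\noindent
{\bf Theorem A} {\it {\rm (i)} Almost every point of $\M$ is the initial value of a unique generalised solution $\bar\I:\R\to\M$.

{\rm (ii)} Let $T,\epsilon>0$. Outside a set of initial data in $\K$ whose probability tends to $0$ with $\mu$, the solution of $X$ exists and remains in $\Omega$ for $|t|\le T/\mu$, and
\[
|\I(t)-\bar\I(\mu t)|\le\mu^{\frac13-\epsilon}\qquad\forall\ |t|\le T/\mu,
\]
where $\bar \I$ is the generalised solution with $\bar\I(0)=\I(0)$.}

\medskip\noindent
The semi--major axes can be controlled for a diverging number of secular periods.

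\medskip\noindent
{\bf Theorem B} {\it There is $C=C(n,a_-,a_+)$ such that, for all $\mu\le\frac12$, $T>0$ and $0<\sigma\le1$, the following holds outside a set of initial data in $\K$ of probability at most
\[
C\,\sigma^{-1}\big(\mu^{\frac13}+\mu^{\frac43}T\big)\,|\log\mu|^5 .
\]
The solution of $X$ exists and remains in $\Omega$ for $|t|\le T$, and $|a_i(t)-a_i(0)|\le\sigma$ for all $i$ and all $|t|\le T$.}

\medskip\noindent
In particular, the probability that a planet is ejected before the time $\mu^{-4/3+\epsilon}$ tends to zero. The level sets of the averaged Newtonian potential
\[
{\rm U}:=\sum_{i<j}m_im_j\av{|x_i-x_j|^{-1}}
\]
are also nearly invariant beyond the secular time.

\medskip\noindent
{\bf Theorem C} {\it Let $0<\epsilon<\frac1{15}$. With probability tending to $1$ as $\mu\to0$, one has $|{\rm U}(\I(t))-{\rm U}(\I(0))|\le\mu^{\epsilon/2}$ for all $|t|\le\mu^{-\frac{16}{15}+\epsilon}$.}

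\medskip
The three results rest on one estimate, Theorem~\ref{AT}. Its proof never follows a planet through an encounter. We split the force according to the distances between the bodies, remove the pieces of large mean size by a homological equation, and bound what is left using the invariance of volume. The main point is a bound on the correlation between two near--intersections of the same pair of ellipses. It requires no transversality, and it covers ellipses which graze the Sun.

We do not claim that the exponents are optimal. The number $\mu^{1/3}$ is the size of Hill's sphere. If successive encounters were independent, the time in Theorem~B would be $\mu^{-2}$, up to logarithms. Nor do we treat the planar problem. There the Newtonian force is not locally integrable, and we do not expect Theorem~A to hold.

We close this section with an account of earlier work. For separated ellipses much stronger results are known, from {\sc kam} theory \cite{Ar,Fe,CP} and from Nekhoroshev theory \cite{Nek,Nie}. Orbits of three planets along which a semi--major axis drifts are constructed in \cite{CFG}. Averaging theorems in measure, for regular perturbations, are due to Anosov \cite{An}, Kasuga \cite{Ka} and Neishtadt \cite{Nei}. We borrow from them the cut--off near resonances and the use of the volume; see also \cite{Ca}.

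The continuation of secular solutions across $\Sigma$ was introduced for the restricted problem (here, $n=2$ and one mass equal to zero) in \cite{GM}, and developed in \cite{Gr,GT,MG}. Those papers analyse the averaged equations, and their comparisons with the true motions are numerical. Rigorous estimates are given in \cite{RNP,PA} for resonant motions which stay outside Hill's sphere. Chen and Pinzari \cite{ChP} prove that the levels of the Euler integral, which are also levels of the simply averaged potential, are nearly invariant close to collisions in an averaged planar three--body problem. They single out the validity of averaging near collisions as a crucial question, which they leave open. Theorem~A answers this question in the spatial planetary setting, where all the mean anomalies are fast; it does not cover the regime of \cite{ChP}. Finally, collision orbits have zero measure \cite{Sa}, although in the planar circular restricted problem they become dense in the crossing region as $\mu\to0$ \cite{GKZ}. We know of no earlier proof that typical motions obey secular theory through a crossing.

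\section{An Averaging Theorem for Newtonian perturbations}

By the scaling symmetry of Newton's equations we may assume $a_+\le\frac14$, so that $|x_i|\le\frac12$ on $\K$. By reversibility we consider only $t\ge0$. We write $A\lesssim B$ if $A\le CB$ with $C=C(n,a_-,a_+)$, and we put
\[
\delta:=\mu^{1/3},\qquad L:=|\log\mu|,\qquad g_i:=\sqrt{1-|e_i|^2}=|G_i|/\sqrt{a_i}.
\]
The symbol $\E$ denotes the mean on $\K$, and $\E_a$ the mean at fixed $a=(a_1,\dots,a_n)$. Delaunay's coordinates show that the planets are independent under $\PP$. For each of them, the following variables are independent: $a_i$, which has a bounded density; $g_i$, which has density $2g$ on $(0,1)$; the orientation of the ellipse, uniform in ${\rm SO}(3)$; and $\ell_i$, uniform on the circle.

\subsection{Invariant norms}

The shifts of the mean anomalies define a smooth symplectic action of ${\mathbb T}^n$ on $\Omega$. One has $N=\sum\omega_i\partial_{\ell_i}$, with $\omega_i=\kappa_ia_i^{-3/2}$. ``Invariant'' will mean invariant under this action. The next two lemmata are proved in Appendix~\ref{tech}.

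\begin{lemma}\label{norm}
On the phase space of one planet, with $a\in[a_-,a_+]$, there is an invariant norm on tangent vectors $\xi=(\xi_x,\xi_v)$ such that
\[
|da(\xi)|\le\|\xi\|,\quad|\xi_x|\lesssim|x|^{-\frac12}\|\xi\|,\quad|\xi_v|\lesssim|x|^{-2}\|\xi\|,\quad\|(0,\xi_v)\|\lesssim|x|^{-\frac12}|\xi_v|.
\]
\end{lemma}

We denote by $\|d_lf\|$ the dual norm of the differential of $f$ with respect to the $l^{\rm th}$ planet. We introduce the invariant functions
\[
W_l:=\sum_{m\ne l}\av{|x_l|^{-\frac12}\big(|x_l-x_m|^{-2}+|x_m|^{-2}\big)},\qquad
\nu_{ij}(r):=\av{|x_i|^{-\frac12}\one_{|x_i-x_j|\le r}}.
\]
By Lemma~\ref{norm}, if $\|d_lf\|\le M_l$ with $M_l$ invariant, then
\begin{equation}\label{Pf}
\E|Pf|\lesssim\sum_l\E[M_lW_l].
\end{equation}

\begin{lemma}\label{mom}
{\rm (a)} At fixed $a$, the law of $x_l$ has density $\lesssim|x|^{-1/2}$. The function $\av{\one_{|x_l|\le\rho}}$ is $\lesssim\rho^{3/2}$, and it vanishes unless $g_l\lesssim\rho^{1/2}$.

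{\rm (b)} At fixed $a$ and $g_1,\dots,g_n$, the mean of $W_l$ is
\[
\lesssim\sum_{m\ne l}\Big(\frac1{g_m}+\log\frac2{g_l}\,\log\frac2{|e_m|}\Big).
\]
In particular, $\E W_l\le\E[W_l/g_l]\lesssim1$.

{\rm (c)} For $0<r\le1$, one has $\E_a\nu_{ij}(r)\lesssim r^3$ and $\E_a[\nu_{ij}(r)W_i]\lesssim r^3\log^3(2/r)$.
\end{lemma}

\subsection{The Averaging Theorem}

Let $z(t)$ be the solution of $X$ with $z(0)\in\K$. Its {\it exit time} $\tex$ is the supremum of the times up to which it exists and lies in $\K$. We put $T_*:=\min\{T,\tex\}$. Since $X$ preserves the volume,
\begin{equation}\label{Liou}
\E\int_0^{T_*}f(z(t))\,dt\le T\,\E f\qquad\forall\ f\ge0 .
\end{equation}
In particular, almost every solution spends zero time above $\Sigma$. As $|S_i|\lesssim W_i$, the following quantity is almost surely well defined for $t<\tex$:
\[
{\cal E}(t):=\I(t)-\I(0)-\mu\int_0^tS(\I(t'))\,dt' .
\]

\begin{theorem}[Averaging Theorem]\label{AT}
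For all $T>0$,
\[
\E\sup_{0\le t<T_*}|{\cal E}(t)|\lesssim\delta L^5\,(1+\mu T).
\]
Moreover, almost every solution with $\tex<\infty$ continues in $\Omega$ beyond $\tex$, and has $a_i(\tex)\in\{a_-,a_+\}$ for some $i$.
\end{theorem}

\subsection{The Step Lemma}

Let $f$ be a smooth function of two planets $i,j$ only. We write $f=\sum_{k\in{\mathbb Z}^2}f_k$, with $\partial_{\ell_l}f_k=\ii k_lf_k$ for $l=i,j$. Then $f_0=\av f$ and $Nf_k=\ii(k\cdot\omega)f_k$, where $k\cdot\omega=k_i\omega_i+k_j\omega_j$.

\begin{lemma}[Step Lemma]\label{step}
Let $\lambda_i,\lambda_j\in[\delta^3,1]$ and $\Lambda:=\max\{\lambda_i,\lambda_j\}$. Assume that, on $\K$ and for $l=i,j$,
\begin{equation}\label{Four}
|f_k|+\lambda_l\|d_lf_k\|\lesssim w\,\pi_k,\qquad\pi_k:=(1+\lambda_i|k_i|)^{-3}(1+\lambda_j|k_j|)^{-3},
\end{equation}
where $w$ is invariant, and that $\E_aw\lesssim\eta$ and $\E_a[wW_l]\lesssim q_l$ for all $a$. Then there is a smooth function $\chi$ such that $R:=X\chi+f-\av f$ and $\chi$ satisfy
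\[
|\chi|\lesssim\frac w{\delta\Lambda},\qquad
\E|R|\lesssim\delta L\,\frac\eta\Lambda+\mu\sum_{l=i,j}q_l\Big(\frac1{\delta\Lambda^2}+\frac{L^2}{\lambda_l\Lambda}\Big).
\]
\end{lemma}

\noindent{\bf Proof\ } Fix a smooth even function $\psi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We take
\[
\chi:=\ii\sum_{k\ne0}\frac{1-\psi(k\cdot\omega/\delta)}{k\cdot\omega}f_k,\qquad\text{so that}\qquad R=\sum_{k\ne0}\psi(k\cdot\omega/\delta)f_k+\mu P\chi .
\]
Let $D_k:=|k\cdot\omega|+\delta$. Since $\|d_l(k\cdot\omega)\|\lesssim|k|$, we have
\begin{equation}\label{chi}
|\chi|\lesssim w\sum_{k\ne0}\frac{\pi_k}{D_k},\qquad
\|d_l\chi\|\lesssim w\sum_{k\ne0}\pi_k\Big(\frac1{\lambda_lD_k}+\frac{|k|}{D_k^2}\Big).
\end{equation}
The sums depend only on $a$. The frequencies have a bounded density on a box, so
\begin{equation}\label{div}
\PP(|k\cdot\omega|\le2\delta)\lesssim\frac\delta{|k|},\qquad\E\frac1{D_k}\lesssim\frac{\log(2|k|/\delta)}{|k|},\qquad\E\frac{|k|}{D_k^2}\lesssim\frac1\delta .
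\end{equation}
For $\lambda\in[\delta^3,1]$ and $c\in\R$ one has
\[
\sum_{m\in\mathbb Z}(1+\lambda|m|)^{-2}\lesssim\frac1\lambda,\qquad\sum_{m\in\mathbb Z}\frac{(1+\lambda|m|)^{-2}}{1+|m-c|}\lesssim L;
\]
the second bound follows by separating the terms with $|m-c|\le1/\lambda$. Suppose, by symmetry, that $\Lambda=\lambda_i$. For each $k_i$, only boundedly many $k_j$ give $|k\cdot\omega|\le1$. Also, $\log(2|k|/\delta)\lesssim L\pi_k^{-1/3}$. Summing first over $k_j$ and then over $k_i$, we find
\begin{equation}\label{sums}
\sum_{k\ne0}\frac{\pi_k}{D_k}\lesssim\frac1{\delta\Lambda},\qquad\sum_{k\ne0}\frac{\pi_k}{|k|}\lesssim\frac L\Lambda,\qquad\sum_{k\ne0}\pi_k\,\E\frac1{D_k}\lesssim\frac{L^2}\Lambda .
\end{equation}
The first inequality gives the bound on $\chi$. The second one, with \eqref{div}, shows that the first term of $R$ has mean modulus $\lesssim\delta L\eta/\Lambda$.

For $C$ large, $D_k\gtrsim|k|$ outside the cone $|k_j|\le C|k_i|$, while the sum of $\pi_k$ over this cone is $\lesssim\Lambda^{-2}$. Therefore
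\[
\sum_{k\ne0}\pi_k\,\E\frac{|k|}{D_k^2}\lesssim\frac1{\delta\Lambda^2}+\frac L\Lambda\lesssim\frac1{\delta\Lambda^2}.
\]
We now insert \eqref{chi} into \eqref{Pf} and integrate at fixed $a$ first. The last inequality and \eqref{sums} give the bound on $\E|P\chi|$. $\quad\square$

\subsection{Proof of the Averaging Theorem}

Let $A$ be a component of $\I_i$, and let $f:=PA=\kappa_i^{-1}F_i\cdot\partial_{v_i}A$.

\paragraph{\it Step 1. Splitting the force.}
The letters $r,\rho_i,\rho_j$ will range in $\{1,\frac12,\frac14,\dots\}$. Fix a smooth $\beta\ge0$, supported in $[\frac12,2]$, with $\sum_r\beta(s/r)=1$ for $0<s\le1$. We multiply the $j^{\rm th}$ summand of \eqref{F} by $\beta(|x_i|/\rho_i)\beta(|x_j|/\rho_j)$, and put $\rho:=\max\{\rho_i,\rho_j\}$. For each $r\le\rho/16$, the direct part of this product, multiplied by $\beta(|x_i-x_j|/r)$, is called a {\it close} piece. It vanishes unless $\rho_i,\rho_j\ge\rho/8$, which we assume. What remains of the product is called a {\it distant} piece.

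This gives a decomposition $f=\sum_\alpha f_\alpha$ into smooth functions of two planets. We attach to them the following numbers:
\[
\begin{array}{l|ccc}
 & c_\alpha & \lambda_l\ (l=i,j) & \eta_\alpha\\ \hline
\text{close} & \rho^{-1/2}r^{-2} & r\rho^{1/2} & r\rho^{3/2}\\[2pt]
\text{distant} & \rho_i^{-1/2}\rho_j^{-2} & \rho_l^{3/2} & \rho_i^2\rho_j^{1/2}
\end{array}
\]
We let $w_\alpha:=c_\alpha\av{\one_\alpha}$, where $\one_\alpha$ is the indicator of the support of the cut--offs.

\paragraph{\it Step 2. Bounds.}
On that support $|v_l|\lesssim\rho_l^{-1/2}$. The entries of $\partial_{v_i}A$ are linear in $v_i$, linear in $x_i$, or bilinear. Hence, for derivatives up to any fixed order,
\begin{equation}\label{symb}
|\partial_x^p\partial_v^{p'}f_\alpha|\lesssim c_\alpha\one_\alpha\prod_{l=i,j}\big(\rho_l^{1/2}/\lambda_l\big)^{|p_l|}\,\rho_l^{|p'_l|/2}.
\end{equation}
Note that $\lambda_l\lesssim\rho_l^{3/2}$. Thus the operator $v_l\cdot\partial_{x_l}-|x_l|^{-3}x_l\cdot\partial_{v_l}=a_l^{-3/2}\partial_{\ell_l}$ preserves \eqref{symb}, with $c_\alpha$ replaced by $c_\alpha/\lambda_l$. By Lemma~\ref{norm}, taking $\|d_l\cdot\|$ costs the same factor. So, for $m,m'\le3$,
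\[
|\partial_{\ell_i}^m\partial_{\ell_j}^{m'}f_\alpha|+\lambda_l\|d_l\partial_{\ell_i}^m\partial_{\ell_j}^{m'}f_\alpha\|\lesssim c_\alpha\one_\alpha\lambda_i^{-m}\lambda_j^{-m'}.
\]
Since the norm is invariant, integration by parts on the torus gives \eqref{Four} with $w=w_\alpha$.

By Lemma~\ref{mom}(a), $\E_a\one_\alpha\lesssim r^3\rho^2$ for close pieces and $\E_a\one_\alpha\lesssim(\rho_i\rho_j)^{5/2}$ for distant ones. In both cases $\E_aw_\alpha\lesssim\eta_\alpha$. We call $\alpha$ {\it large} if $\eta_\alpha\ge\delta$, and {\it small} otherwise. There are ${\rm O}(m+1)$ pieces with $2^{-m-1}<\eta_\alpha\le2^{-m}$. Hence there are ${\rm O}(L^2)$ large pieces, and
\begin{equation}\label{small}
\sum_{\alpha\ \rm small}\E|f_\alpha-\av{f_\alpha}|\lesssim\delta L .
\end{equation}
Large pieces have $\lambda_l\ge\delta^3$, $\rho\ge\delta$, and $\E_a[w_\alpha W_l]\lesssim q_l$ with
\[
q_i=q_j=r\rho^{-\frac12}L^3\quad\text{(close)};\qquad q_i=\rho_i^2L,\quad q_j=\rho_i^{\frac32}\rho_j^{\frac12}L\quad\text{(distant)}.
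\]
For close pieces this is Lemma~\ref{mom}(c), because $\av{\one_\alpha}\le\min\{\nu_{ij}(2r),\nu_{ji}(2r)\}$. For distant ones, we use $\av{\one_\alpha}\lesssim(\rho_i\rho_j)^{3/2}$ and integrate Lemma~\ref{mom}(b) over $\{g_i\lesssim\rho_i^{1/2},\ g_j\lesssim\rho_j^{1/2}\}$. The integral is $\lesssim\rho_i\rho_j^{1/2}L$ for $l=i$, and $\lesssim\rho_i^{1/2}\rho_jL$ for $l=j$.

\paragraph{\it Step 3. Application of the Step Lemma.}
Let $\alpha$ be large. In all cases $\eta_\alpha\le\Lambda$. If $\alpha$ is close, then $\lambda_l=\Lambda$ and $q_l/\Lambda^2=L^3/\eta_\alpha\le L^3/\delta$. If $\alpha$ is distant, then $\Lambda=\rho^{3/2}$ and
\[
\frac{q_l}{\Lambda^2}\le\frac L\rho\le\frac L\delta,\qquad\frac{q_i}{\lambda_i\Lambda}\le\frac L\rho\le\frac L\delta,\qquad\frac{q_j}{\lambda_j\Lambda}\le\frac L{\rho_j}\le\frac L{\delta^2}.
\]
So Lemma~\ref{step} provides $\chi_\alpha$ and $R_\alpha$ with
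\begin{equation}\label{R}
\E|R_\alpha|\lesssim\delta L+\mu\delta^{-2}L^3\lesssim\delta L^3 .
\end{equation}

\paragraph{\it Step 4. The size of $\chi_\alpha$ along the motion.}
We claim that
\begin{equation}\label{supchi}
\E\sup_{t<T_*}\mu|\chi_\alpha(z(t))|\lesssim\delta L^3(1+\mu T).
\end{equation}
If $\alpha$ is distant, then $w_\alpha/\Lambda\lesssim(\rho_i\rho_j)^{-1/2}\le1/\delta$. So $\mu|\chi_\alpha|\lesssim\delta$ everywhere on $\K$. If $\alpha$ is close, then
\[
\mu|\chi_\alpha|\lesssim B:=\delta^2\rho^{-1}r^{-3}\av{\psi\big(|x_i-x_j|/(2r)\big)}.
\]
The function $B$ is invariant, so $XB=\mu PB$. By Lemma~\ref{norm}, $\|d_iB\|\lesssim\delta^2\rho^{-1}r^{-4}\nu_{ij}(4r)$, and similarly for $j$. Then \eqref{Pf} and Lemma~\ref{mom}(c) give
\[
\E B\lesssim\delta^2/\rho\le\delta,\qquad\E|PB|\lesssim\delta^2L^3/(r\rho)\le\delta L^3 .
\]
Since $B(z(t))\le B(z(0))+\mu\int_0^t|PB|\,dt'$, the claim follows from \eqref{Liou}.

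\paragraph{\it Step 5. Conclusion.}
Outside $\Sigma$ we have
\[
X\Big(A+\mu\sum_{\alpha\ \rm large}\chi_\alpha\Big)=\mu\av f+\mu\sum_{\alpha\ \rm large}R_\alpha+\mu\sum_{\alpha\ \rm small}\big(f_\alpha-\av{f_\alpha}\big).
\]
The function $\av f$ differs from the corresponding component of $S$ by ${\rm O}(\mu W_i)$. We integrate in time and use \eqref{Liou}, \eqref{small}, \eqref{R} and \eqref{supchi}. This proves the estimate.

The time derivatives of $\log|G_i|$ and $\log|x_i-x_j|$ are $\lesssim|F_i|/g_i$ and $\lesssim(|v_i|+|v_j|)/|x_i-x_j|$, respectively. Both functions are integrable on $\K$, by Lemma~\ref{mom}(b). By \eqref{Liou}, along almost every solution with $\tex<\infty$ all the $|G_i|$ and $|x_i-x_j|$ stay away from zero on $[0,\tex)$. So do the $|x_i|\ge|G_i|^2/2$. Such a solution stays in a compact subset of $\Omega$ free of collisions, and it can leave $\K$ only through $a_i=a_\pm$. $\quad\square$

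\section{The secular vector--field}

\subsection{Nodal distances}

Let $\M'\subset\M$ be the set where no two ellipses are coplanar. On $\M'$ each pair $i<j$ has two nodes $\nn=\pm G_i\times G_j/|G_i\times G_j|$, and two {\it nodal distances}
\begin{equation}\label{d}
d=\frac{|G_i|^2}{1+e_i\cdot\nn}-\frac{|G_j|^2}{1+e_j\cdot\nn}.
\end{equation}
The set $\Sigma\cap\M'$ is the union of their zero sets. Any two nodal distances have independent differentials. For different pairs, this is seen by dilating an ellipse which belongs to only one of them. For the same pair, it is seen by varying $|G_i|$ and $e_i\cdot\nn$. We endow $\M$ with the image of Lebesgue measure, which is a smooth volume.

For the restricted problem, and with Lipschitz regularity, the next lemma is contained in \cite{GT}. A short proof is given in Appendix~\ref{sing}.

\begin{lemma}\label{local}
Near any point of $\M'$ one has $S=S_0+\sum_d{\rm sign}(d)\,S_d$, where $d$ runs over the nodal distances which vanish at that point and the fields $S_0$, $S_d$ are $C^2$.
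\end{lemma}

For $\varphi\in C_c^\infty(\M)$ we have $\int_\M S\varphi=\sum_i\int_\Omega F_i\cdot\partial_{v_i}(\varphi\circ\I)=0$, because $F_i$ is locally integrable and independent of $v$. So $S$ is divergence--free in the sense of distributions. Near a point where exactly one $d$ vanishes, the one--sided fields $S^\pm=S_0\pm S_d$ therefore satisfy
\begin{equation}\label{normal}
S^+d=S^-d\qquad\text{on }\{d=0\}.
\end{equation}
Thus $b:=Sd$ extends to a Lipschitz function near that point. We call the point a {\it regular crossing} if $b\ne0$ there. We let $\M_{\rm reg}$ be the union of $\M'\setminus\Sigma$ and the regular crossings. It is an open set.

\subsection{Generalised solutions}

Near a regular crossing, $d$ is strictly monotone along any generalised solution. Hence exactly one generalised solution passes through the crossing, and it consists of an arc of $S^-$ and an arc of $S^+$. This defines a continuous local flow on $\M_{\rm reg}$. It preserves the volume, because $S$ is divergence--free on each side of $\Sigma$ and the two fluxes agree by \eqref{normal}.

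\begin{proposition}\label{complete}
Almost every orbit of this flow is defined for all times.
\end{proposition}

\noindent{\bf Proof\ } The argument is in the spirit of \cite{Ai}. The $a_i$ are constant, so we may restrict them to $[a_-,a_+]$, and the analogue of \eqref{Liou} holds. Let $\iota$ be the angle between $G_i$ and $G_j$. Then
\[
\big|S\log|G_i\times G_j|\big|\lesssim\frac{\av{|F_i|}}{g_i\sin\iota}+\frac{\av{|F_j|}}{g_j\sin\iota}.
\]
We check that the right hand side is integrable. Since $\E g_i^{-1}<\infty$, it is enough to bound the mean of $|F_i|/\sin\iota$ uniformly in $(x_i,v_i)$. The force due to a third planet is independent of $\iota$, and both factors have bounded mean. For the force due to the planet $j$, we rotate $v_j$ about $x_j$. The direction of $G_j$ describes a great circle, on which the mean of $1/\sin\iota$ is $\lesssim\log(2/|\hat G_i\cdot\hat x_j|)$; hats denote unit vectors. As a function of $x_j$ in the unit ball, this lies in every Lebesgue space with finite exponent. The function $|x_j|^{-1/2}|x_j-y|^{-2}$ has bounded norm in the space with exponent $11/10$, uniformly in $y$. H\"older's inequality gives the bound.

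Thus, for almost every orbit with a finite lifetime, all the $|G_i\times G_j|$ stay away from zero. The orbit remains in a compact subset of $\M'$, where $S$ is bounded by Lemma~\ref{local}. It therefore converges to a point of $\M'\setminus\M_{\rm reg}$. At that point either two nodal distances $d,d'$ vanish, or exactly one vanishes and $b=0$. In the two cases we consider, respectively,
\[
\Psi=\log(|d|+|d'|),\qquad\Psi=\log(|d|+b^2).
\]
In a small neighbourhood ${\cal O}$ of the point, $|S\Psi|$ is bounded by a multiple of $(|d|+|d'|)^{-1}$, respectively of $|b|/(|d|+b^2)\le|d|^{-1/2}$. So it is integrable on ${\cal O}$. Hence $\one_{\cal O}|S\Psi|$ has finite integral on bounded time intervals along almost every orbit, and such an orbit cannot converge in finite time to a point of ${\cal O}$ where $\Psi=-\infty$. Countably many pairs $({\cal O},\Psi)$ account for all the points of $\M'\setminus\M_{\rm reg}$. $\quad\square$

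\medskip
Although $S$ is discontinuous, its solutions are stable under errors which are small in integral form.

\begin{proposition}\label{stab}
Let $\bar\I:\R\to\M_{\rm reg}$ be an orbit and let $T>0$. There is $C_*>0$ with the following property. If $\I:[0,T']\to\M$, with $T'\le T$, is continuous, lies outside $\Sigma$ for almost all $\tau$, and satisfies
\[
\Big|\I(\tau)-\bar\I(0)-\int_0^\tau S(\I(\tau'))\,d\tau'\Big|\le\gamma\le1/C_*\qquad\forall\ \tau\in[0,T'],
\]
then $|\I-\bar\I|\le C_*\gamma$ on $[0,T']$. The same $C_*$ serves for all initial values close to $\bar\I(0)$.
\end{proposition}

\noindent{\bf Proof\ } Away from the finitely many crossing times Gronwall's lemma applies. So it is enough to propagate the estimate across an interval $[\tau_0-\vartheta,\tau_0+\vartheta]$, or its part in $[0,T']$, where $p=\bar\I(\tau_0)\in\Sigma$. Extend the vanishing nodal distance $d$ smoothly to $\R^{7n}$, and let $l$ be its differential at $p$. Below, $C$ does not depend on the small number $\vartheta$.

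Let $D_0$ be $2\gamma$ plus the value of $|\I-\bar\I|$ at the beginning of the interval. Consider an initial subinterval on which $D:=\sup|\I-\bar\I|\le\vartheta$. Let $m$ be the measure of the set of its times where $d(\I)$ and $d(\bar\I)$ have opposite signs. Both curves are within $C\vartheta$ of $p$, and there $|l(S^+-S^-)|\le C\vartheta$ by \eqref{normal}. Subtracting the integral equations, we get
\[
D\le D_0+C\vartheta D+Cm,\qquad\sup|l(\I-\bar\I)|\le C(D_0+\vartheta D+\vartheta m).
\]
At a time where the signs are opposite, transversality gives
\[
|\tau-\tau_0|\le C|d(\bar\I)|\le C|d(\I)-d(\bar\I)|\le C|l(\I-\bar\I)|+C\vartheta D .
\]
Hence $m\le C(D_0+\vartheta D+\vartheta m)$. For $\vartheta$ small and fixed, it follows that $m\le C(D_0+\vartheta D)$, and then that $D\le CD_0$. If $CD_0<\vartheta$, this bound extends to the whole interval by continuity. Nearby orbits cross $\Sigma$ at nearby points and times, so the constants are locally uniform. $\quad\square$

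\subsection{Existence of crossings}

The following result is not used in the proofs. It shows that Theorem~A cannot be reduced to the classical case by discarding a small set of data.

\begin{proposition}\label{occur}
If $m_1+m_2>0$, regular crossings exist. Hence an open set of secular solutions crosses $\Sigma$ and, by Poincar\'e recurrence, almost all of them do so infinitely often.
\end{proposition}

\noindent{\bf Proof\ } Take two coplanar, equally oriented ellipses which meet transversally at two points $p,p'$ not aligned with the Sun. Tilt the second one by a small angle $\iota$ about the line through the Sun and $p$. We estimate $b$ at points outside $\Sigma$ next to this configuration, uniformly in $\iota$, and first for $n=2$.

The map $(\ell_1,\ell_2)\mapsto x_1-x_2$ is uniformly an immersion where it is small. So the components of $S$ are, up to bounded terms, fields of single layers with smooth densities, and are bounded \cite{Ke}. Let $\nn$ be the node near $\hat p$, and write $x_l=s_l\nn+t_lu_l$ with $u_l=\hat G_l\times\nn$. Along \eqref{sec}, $\nn\cdot G_1'=m_2{\cal T}$ and $\nn\cdot G_2'=-m_1{\cal T}$, where
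\[
{\cal T}=\nn\cdot\av{\frac{x_1\times x_2}{|x_1-x_2|^3}}=\pm\sin\iota\av{\frac{t_1t_2}{|x_1-x_2|^3}}.
\]
Where $t_1t_2<0$ one has $|t_1t_2|\le|x_1-x_2|^2$, so this region contributes ${\rm O}(1)$ to the last average. A square of side $\iota$ near $p'$ contributes at least $c/\iota$, with $c>0$. Thus $|{\cal T}|$ is bounded below.

Differentiating $\nn\cdot G_l=0$, we see that $\nn'\cdot\hat G_1$ and $\nn'\cdot\hat G_2$ are bounded, and that their difference is bounded away from zero. As $\hat G_2=\cos\iota\,\hat G_1\pm\sin\iota\,u_1$, it follows that $|\nn'\cdot u_1|\to\infty$ as $\iota\to0$. The derivative of \eqref{d} with respect to $\nn$ in the direction $u_1$ stays away from zero, by transversality at $p$. All the other terms of $b=d'$ are bounded, so $|b|\to\infty$. If $n>2$, we place the other planets on disjoint ellipses in generic planes, so far away that their contribution to $S_1$, $S_2$ is negligible compared with $(m_1+m_2)|{\cal T}|$. $\quad\square$

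\section{Proofs of Theorems A, B and C}

We apply Theorem~\ref{AT} to the larger domain defined by $[a_-/2,2a_+]$, after rescaling so that $2a_+\le\frac14$. Exit times now refer to this domain. Restricting the initial data to $\K$ only changes the constants.

\paragraph{Proof of Theorem B.}
The $h_i$--component of ${\cal E}(t)$ is $h_i(t)-h_i(0)$. Let $c=c(a_-,a_+)>0$ be small. By Markov's inequality, outside a set of the stated probability, $|h_i(t)-h_i(0)|\le c\sigma$ for all $i$ and $t<T_*$. Then $|a_i(t)-a_i(0)|\le\min\{\sigma,a_-/4\}$ for $t<T_*$. By the last assertion of Theorem~\ref{AT}, almost all these solutions have $\tex>T$. $\quad\square$

\paragraph{Proof of Theorem A.}
Part (i) follows from Proposition~\ref{complete} and the local uniqueness noted before it. For (ii), take a compact set ${\cal Q}$ of initial values of complete orbits, whose probability is as close to $1$ as we wish. Proposition~\ref{stab} holds on ${\cal Q}$ with a single constant $C_*$. By Theorem~B and Theorem~\ref{AT}, with probability tending to $1$,
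\[
\tex>T/\mu,\qquad\sup_{t\le T/\mu}|{\cal E}(t)|\le\delta L^6 .
\]
Almost surely, $\I(t)\notin\Sigma$ for almost all $t<\tex$. If also $\I(0)\in{\cal Q}$ and $\mu$ is small, Proposition~\ref{stab} applies to $\tau\mapsto\I(\tau/\mu)$. It gives $|\I(t)-\bar\I(\mu t)|\le C_*\delta L^6\le\mu^{1/3-\epsilon}$. $\quad\square$

\paragraph{Proof of Theorem C.}
Let $\{\cdot,\cdot\}_i$ be the Poisson bracket in $(x_i,v_i)$. The torus action preserves it, so $m_i\av{F_i\cdot\partial_{v_i}{\rm U}}=\{{\rm U},{\rm U}\}_i=0$ outside $\Sigma$. If $m_i=0$, then ${\rm U}$ does not depend on the planet $i$. Hence $S{\rm U}=0$ outside $\Sigma$.

Put $\tau:=\mu^{-1/15+\epsilon}$, $T:=\tau/\mu$ and $\sigma:=\mu^{1/15}$. We write ${\rm U}=A+\sum_{r\le\sigma}{\rm U}_r$, where
\[
{\rm U}_r:=\sum_{i<j}m_im_j\av{\frac{\beta(|x_i-x_j|/r)}{|x_i-x_j|}},\qquad A:=\sum_{r>\sigma}{\rm U}_r .
\]
For $r\le\sigma$ we have $\|d_i{\rm U}_r\|\lesssim r^{-2}\sum_j\nu_{ij}(2r)$. By \eqref{Pf} and Lemma~\ref{mom}(c), $\E|P{\rm U}_r|\lesssim r\log^3(2/r)$, and the same bound holds for $\E|S{\rm U}_r|$. Also, $SA=-\sum_{r\le\sigma}S{\rm U}_r$. By \eqref{Liou}, both the total variation of ${\rm U}-A$ on $[0,T_*)$ and $\mu\int_0^{T_*}|SA|\,dt$ have mean $\lesssim\tau\sigma L^3=\mu^\epsilon L^3$.

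The function $A$ extends to $\R^{7n}$ with $\|A\|_{C^2}\lesssim\sigma^{-3}$ (Appendix~\ref{tech}). An integration by parts gives
\begin{align*}
\Big|A(\I(t))-A(\I(0))-\mu\int_0^tSA\,dt'\Big|&=\Big|\int_0^t\nabla A(\I)\cdot\dot{\cal E}\,dt'\Big|\\
&\lesssim\sigma^{-3}\Big(1+\int_0^t|\dot\I|\,dt'\Big)\sup_{[0,t]}|{\cal E}| .
\end{align*}
By \eqref{Liou}, $\E\int_0^{T_*}|\dot\I|\,dt\lesssim\tau$. So, with probability tending to $1$, we have $\tex>T$, $\int_0^T|\dot\I|\,dt\le\tau L$ and $\sup_{[0,T]}|{\cal E}|\le\delta\tau L^6$. The right hand side above is then $\lesssim\sigma^{-3}\delta\tau^2L^7=\mu^{2\epsilon}L^7$. Markov's inequality, applied to the two quantities of the previous paragraph, completes the proof. $\quad\square$

\appendix
\section{The singular integral}\label{sing}

We prove Lemma~\ref{local}. Each component of $S$ is a sum, over pairs of planets, of integrals on ${\mathbb T}^2$ of $\phi\cdot\Delta/|\Delta|^3$, with $\Delta=x_i-x_j$ and $\phi$ smooth. At the given point of $\M'$, $\Delta$ vanishes only at the nodes with $d=0$. It is enough to study the integral over a small disc about one of them.

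Take local coordinates $(d,u)$ on $\M$, let $\theta\in\R^2$ be the two mean anomalies measured from the node, and put $y=(\theta,d)\in\R^3$. Then $\Delta=d\,\nn$ for $\theta=0$. At $y=0$ the columns of $\partial_y\Delta$ are non--zero multiples of $v_i$, $v_j$, $\nn$. They are independent, because the orbital planes are distinct. Hence $\Delta=B(y,u)y$, with $B$ smooth and invertible.

In polar coordinates $y=t\varsigma$ the integrand is $t^{-2}K(t,\varsigma,u)$, where $K$ is smooth near $t=0$ and $K(-t,-\varsigma,u)=-K(t,\varsigma,u)$. By Taylor's formula in $t$, the integrand is $k_0+\dots+k_4$ plus a $C^2$ function. Here $k_m$ is homogeneous of degree $m-2$ in $y$, and $k_m(-y,u)=(-1)^{m+1}k_m(y,u)$. So $k:=\partial_d^mk_m$ is odd and homogeneous of degree $-2$. Euler's identity reads $d\,\partial_dk=-{\rm div}_\theta(\theta k)$. For $d\ne0$ it gives
\[
\partial_d^{m+1}\int_{|\theta|\le r_0}k_m=-\frac{r_0}d\oint_{|\theta|=r_0}k .
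\]
The last integral is smooth in $(d,u)$, and it vanishes for $d=0$ because $k$ is odd. So the right hand side is smooth across $d=0$. Integrating $m+1$ times in $d$, we see that on each side of $\{d=0\}$ the integral of $k_m$ is the restriction of a smooth function. Projecting the extended fields on $T\M$ completes the proof. $\quad\square$

\section{Technicalities}\label{tech}

For one planet, $E\in[-\pi,\pi]$ and $\varphi$ denote the eccentric and the true anomaly. We shall use
\begin{equation}\label{kep}
d\ell=\frac{|x|}a\,dE=\frac{|x|^2}{a^2g}\,d\varphi,\qquad|x|=a(1-|e|\cos E)\gtrsim g^2+E^2 .
\end{equation}
These relations imply
\begin{equation}\label{avs}
\av{|x|^{-1}}=1/a,\qquad\av{|x|^{-3/2}}\lesssim\log(2/g),\qquad\av{|x|^{-2}}=1/(a^2g).
\end{equation}

\paragraph{Proof of Lemma~\ref{norm}.}
We use the map of Ligon and Schaaf \cite{LS}. Let $\rho=|x|$, and let $({\bf p},{\bf q})$ be the perihelion frame of the ellipse. Put
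\begin{align*}
u_0&:=1-\frac\rho a+\ii\frac{x\cdot v}{\sqrt a}=|e|\exp(\ii E),\\
u&:=\frac{\rho v}{\sqrt a}+\ii\Big(\frac xa+e\Big)=(g{\bf q}+\ii{\bf p})\exp(\ii E),
\end{align*}
and $s:={\rm Im}\,u_0$. By Kepler's equation,
\[
\zeta=(\zeta_0,\zeta'):=\exp(-\ii s)\,(u_0,u)=\exp(\ii\ell)\,(|e|,\ g{\bf q}+\ii{\bf p}).
\]
So $\|\xi\|:=|da(\xi)|+|d\zeta(\xi)|$ is invariant. Since $|v|\lesssim\rho^{-1/2}$, the $v$--derivatives of $a$, $e$, $u_0$ and $u$ are $\lesssim\rho^{-1/2}$. This gives the last inequality of the lemma.

Now let $\|\xi\|\le1$, and evaluate all differentials on $\xi$. From $e={\rm Im}(\bar\zeta_0\zeta')$ we get $|de|\lesssim1$. From $s={\rm Im}(\exp(\ii s)\zeta_0)$ and $1-{\rm Re}\,u_0=\rho/a$ we get $|ds|\lesssim1/\rho$. Moreover, $du=\ii u\,ds+{\rm O}(1)$ and $|{\rm Re}\,u|\lesssim\rho^{1/2}$. Hence $x=a({\rm Im}\,u-e)$ satisfies $|dx|\lesssim\rho^{-1/2}$, and $v=\sqrt a\,{\rm Re}\,u/\rho$ satisfies $|dv|\lesssim\rho^{-2}$. $\quad\square$

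\paragraph{The bound on $\|A\|_{C^2}$.}
The real and imaginary parts of $\zeta$ form an orthonormal pair in $\R^4$. Up to signs, $(e,G/\sqrt a)$ are the Pl\"ucker coordinates of the plane they span. So the map $(a,\zeta)\mapsto(h,G,e)$, extended to all orthonormal pairs, is a smooth circle bundle over a submanifold of $\R^7$. The part of the base with $a\in[a_-,a_+]$ is compact.

The ellipse is parametrised by $x(\theta)=a({\rm Im}(\exp(\ii\theta)\zeta')-e)$, with $d\ell=(1-{\rm Re}(\exp(\ii\theta)\zeta_0))\,d\theta$. Both expressions are polynomial in $a$, ${\rm Re}\,\zeta$, ${\rm Im}\,\zeta$. Hence ${\rm U}_r$ has $C^2$--norm $\lesssim r^{-3}$ in these variables. It is constant on the fibres, so it descends to the base, and extends to $\R^{7n}$, with a comparable norm. Summing over $r>\sigma$ gives the bound. $\quad\square$

\paragraph{Proof of Lemma~\ref{mom}.}
(a) After integration over the direction of $v$, Lebesgue measure becomes $4\pi|v|\,dx\,dh$, and $|v|\le(2/|x|)^{1/2}$. This gives the density. The other assertions follow from \eqref{kep}.

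\smallskip
(b) The indirect terms are bounded by \eqref{avs}. For the direct ones, we average first over the orientations. With $t=|x_l|$ and $t'=|x_m|$, the mean of $|x_l-x_m|^{-2}$ is
\[
\frac1{2tt'}\log\frac{t+t'}{|t-t'|}\le\frac1{2tt'}\log\frac1{|t-t'|}.
\]
For all $c\in\R$ and $c'>0$, the mean of $\log|c+c'\cos E|$ is at least $\log(c'/2)$. By \eqref{kep}, the mean over $\ell_m$ of the right hand side is therefore $\lesssim t^{-1}\log(2/|e_m|)$. We multiply by $t^{-1/2}$ and use \eqref{avs}.

\smallskip
(c) Take $(i,j)=(1,2)$. Since $\int_{|x-y|\le r}|x|^{-1}dx\lesssim r^3/|y|$, part (a) and \eqref{avs} show that the mean of $\nu_{12}(r)$ over the first planet is $\lesssim r^3$, whatever the second ellipse. This proves the first inequality. It also bounds the contribution of the indirect term of $W_1$ with $m=2$, which is $\lesssim1/g_2$. The terms with $m\ge3$ have mean $\lesssim1$ over the planet $m$, because $\int_{|x|\le1}|x|^{-1/2}|x-y|^{-2}dx\lesssim1$ uniformly in $y$.

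There remains the direct term with $m=2$. Let $x_1'$, $x_2'$ be two further points on the same ellipses, with independent uniform mean anomalies. We claim that, for all $r,s\in(0,1]$,
\begin{equation}\label{two}
J(r,s):=\E_a\Big[|x_1|^{-\frac12}|x_1'|^{-\frac12}\one_{|x_1-x_2|\le r}\one_{|x_1'-x_2'|\le s}\Big]\lesssim r^3s^2\log^2\frac2s .
\end{equation}
The term to be bounded is $\lesssim\sum_ss^{-2}J(r,s)$, with $s$ dyadic. Since $J(r,s)=J(s,r)$, the claim bounds it by a multiple of
\[
\sum_{s\ge r}r^3\log^2\frac2s+\sum_{s<r}s\,r^2\log^2\frac2r\lesssim r^3\log^3\frac2r ,
\]
as required.

To prove \eqref{two}, let $t=|x_1|$, $t'=|x_1'|$, and let $\varphi,\varphi'$ be the true anomalies of these points. We integrate first over the orientation of the first ellipse. Then $x_1$ is uniform on a sphere of radius $t$. Given $x_1$, the point $x_1'$ is uniform on a circle of radius $t'|\sin(\varphi-\varphi')|$. So the two conditions in \eqref{two} hold with probability
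\begin{equation}\label{rot}
\lesssim\min\Big\{1,\frac{r^2}{t^2}\Big\}\,\frac1{t'}\min\Big\{1,\frac s{|\sin(\varphi-\varphi')|}\Big\},
\end{equation}
and they require
\begin{equation}\label{rad}
\big||x_2|-t\big|\le r,\qquad\big||x_2'|-t'\big|\le s .
\end{equation}

Next we integrate over the second planet. Its eccentricity $\varepsilon$ has density $2\varepsilon$. By \eqref{kep}, the variables $y=|x_2|/a_2-1$ and $y'=|x_2'|/a_2-1$ have joint density
\[
\frac{(1+y)(1+y')}{\pi^2}\int_{\max\{|y|,|y'|\}}^1\frac{2\varepsilon\,d\varepsilon}{\sqrt{(\varepsilon^2-y^2)(\varepsilon^2-y'^2)}}\lesssim(1+y)\log\frac2{|y^2-y'^2|}.
\]
Integrating in $y'$ and then in $y$, we find that \eqref{rad} has probability $\lesssim(t+r)\,rs\log(2/s)$. We multiply by \eqref{rot} and use $(t+r)\min\{1,r^2/t^2\}\le2r^2/t$ and $t'\le1$. This gives
\[
J(r,s)\lesssim r^3s\log\frac2s\ \E_a\Big[t^{-\frac32}\,t'^{-2}\min\Big\{1,\frac s{|\sin(\varphi-\varphi')|}\Big\}\Big].
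\]
By \eqref{kep}, the mean of the last two factors over the position of $x_1'$ is $\lesssim g_1^{-1}s\log(2/s)$. By \eqref{avs}, the mean of $t^{-3/2}$ is $\lesssim\log(2/g_1)$. Since $g_1^{-1}\log(2/g_1)$ has finite mean, \eqref{two} follows. $\quad\square$

\end{document}
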